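\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs,algorithm,enumerate,hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\bigo}{\mathcal O}
\newcommand{\size}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\newcommand{\pt}[1]{\langle#1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\prob}{\mathcal P}
\DeclareMathOperator{\expect}{\mathbb E}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ext}{Ext}
\title{An optimal-space replacement for the random oracle\\ in mergeable sketches}
\author{Claude}
\date{Autonomous unpublished manuscript}

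\begin{document}
\maketitle

\begin{abstract}
In 2023 Karayel (arXiv:2307.00985) gave a mergeable cardinality estimation algorithm whose space usage, hash functions included, is optimal. Much of that work goes into replacing an ideal random function by a construction tailored to one data structure. For mergeable sketches in general the standard tool is Nisan's generator, which multiplies the space by $\ln n$, where $n$ is the universe size.
This work removes that loss for \emph{every} sketch whose merge operation is commutative and associative. If the state has $s$ bits and each element receives $b$ random bits, one explicit hash family with a seed of $\bigo(s+b+\ln n+\ln^2(\delta^{-1}))$ bits reproduces the entire distribution of the state up to statistical distance $\delta$. The seed length is optimal for $2^{-\sqrt{s+b+\ln n}}\le\delta<\frac12$. A variant has seed length nearly linear in $s+b+\ln(n/\delta)$ for all $\delta$.
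In particular, commutative branching programs of polynomial width are fooled with a seed of $\bigo(\ln n)$ bits. The previous bound was $\bigo(\ln^2 n)$ in general and $\bigo(\ln n\,(\ln\ln n)^2)$ for abelian groups.
\end{abstract}

\section{Introduction}
In 1985 Flajolet and Martin~\cite{fm} analyzed their cardinality estimator under the assumption that every element of the universe $[n]$ comes with its own independent random bits. This is now called the random oracle model. It remains the setting for HyperLogLog~\cite{hll} and for the work on sharp constants that followed~\cite{pw,jwy}. Since such a function is far too large to be stored, a second line of research builds algorithms from explicit hash families and counts their seeds. For cardinality estimation it runs from Alon et al.~\cite{ams} through Kane et al.~\cite{knw-f0} and B\l{}asiok~\cite{blasiok} to Karayel~\cite{karayel}, who reached optimal space together with a merge operation. Norm estimation has a similar history~\cite{indyk,knw-norms}. In both cases the oracle turned out to be worth only a constant factor and an additive $\bigo(\ln n)$, and in both cases the proof depends on the details of the sketch.

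This work shows that mergeability alone has that consequence. Let us call a sketch \emph{mergeable} if its states form a commutative monoid $(M,+)$ under the merge operation. The state then does not depend on the order of the updates or on the shape of the merge tree. An update for the element $i$ is turned into a state with the help of a hash value $x_i\in\{0,1\}^b$. Collecting the updates of a fixed input by element, the final state is
\begin{equation}\label{eq:sum}
  F(x)=\varphi_0(x_0)+\varphi_1(x_1)+\dots+\varphi_{n-1}(x_{n-1})
\end{equation}
for some functions $\varphi_i:\{0,1\}^b\to M$. This covers bitmaps, registers combined by maximum, bottom-$k$ samples, saturating counters, linear sketches with independent columns, and all their products and quotients. It also covers read-once branching programs whose transition maps commute.\footnote{Two compositions of commuting maps that agree on the start state agree on all reachable states. So a program of width $w$ gives a monoid with at most $w$ elements.}

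The main result (Theorem~\ref{th:main}) is an explicit distribution for $x$ with a seed of
\[
  \bigo\left(s+b+\ln n+\ln^2(\delta^{-1})\right)
\]
bits, under which $F(x)$ is within statistical distance $\delta$ of its ideal distribution whenever $\size M\le2^s$. The construction knows neither $M$ nor the functions $\varphi_i$. Each of the terms $s$, $b$ and $\ln n$ is necessary, and a value $x_i$ can be computed from the seed within the same space. Table~\ref{tab:generators} compares this with earlier generators.

\begin{table}[h]
\centering
\begin{tabular}{lll}
\toprule
Year, Author & Seed Length & Applies to\\
\midrule
1992, Nisan~\cite{nisan} & $\bigo(T\ln n)$ & all monoids\\
1996, Nisan and Zuckerman~\cite{nz} & $\bigo(T+\ln^2(\delta^{-1}))$ & only $n\le\poly(T)$\\
2013, Gopalan et al.~\cite{gmrz} & $\bigo(T+\ln^2(\delta^{-1}))$ & one $0/1$ counter\\
2018, Gopalan, Kane and Meka~\cite{gkm} & $\bigo(T\ln^2T)$ & abelian groups\\
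This work, Theorem~\ref{th:main} & $\bigo(T+\ln^2(\delta^{-1}))$ & all commutative monoids\\
This work, Theorem~\ref{th:small} & $\bigo(T\ln^2T)$ & all commutative monoids\\
\bottomrule
\end{tabular}
\caption{Generators for sums of the form~\eqref{eq:sum}, with $T=s+b+\ln(n/\delta)$.}
\label{tab:generators}
\end{table}

To my knowledge there are two advances:
\begin{itemize}
\item For commutative monoids of size $\poly(n)$, no seed length $o(\ln^2n)$ was known, even for constant $\delta$. We obtain $\bigo(\ln n)$.
\item The bound $\bigo(\ln n)$ is new even for weighted sums of bits modulo an arbitrary number of size $\poly(n)$, a case studied in~\cite{lrtv,gkm}.
\end{itemize}
For some particular monoids a better dependence on $\delta$ is available~\cite{de,gy}. The theorems here concern inputs that are fixed independently of the seed, and answers that are computed from the state without further calls to the hash function.

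The next section explains the approach and its relation to earlier methods. Section~\ref{sec:lindeberg} proves the estimates for sums in monoids on which everything rests, and Section~\ref{sec:tools} collects standard pseudo-random objects. Section~\ref{sec:family} presents a hash family with polynomial description length, which Section~\ref{sec:main} compresses to optimal size. Very small errors are treated in Section~\ref{sec:small}. The remaining sections discuss optimality, runtime and open questions.

\section{Background}
Indyk~\cite{indyk} observed that~\eqref{eq:sum} can be evaluated by reading $x$ once with $s$ bits of memory, no matter how often the actual algorithm looks at each $x_i$. Hence Nisan's generator applies, at the price of a factor $\ln n$. Armoni's refinement~\cite{armoni,knw-norms} saves at most a factor $\ln s$ of this. The generator of Nisan and Zuckerman loses only a constant factor, but it produces only $\poly(s)$ bits. Our task is therefore to bring the number of random bits down from $nb$ to a polynomial in $s+b+\ln n$, in such a way that a small-space program can still read them once.

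A natural way to do so is to hash the universe into a few cells and to use bounded independence inside each cell. By commutativity the cells can be summed one after the other. Meka and Zuckerman~\cite{mz} used such a scheme for threshold functions, with an analysis by Lindeberg's method: one cell is exchanged at a time, and the test is smooth enough that only a few moments of the cell matter. For tests like parity one also needs cells of geometrically decreasing sizes, as in~\cite{nn,lrtv,gkm}. The most general result of this kind is due to Gopalan, Kane and Meka~\cite{gkm}, and it was applied to linear sketches by Jayaram and Woodruff~\cite{jw}. It works through characters. In a group this needs an exponentially small error for each character, which costs additional logarithmic factors. In a monoid the characters may carry almost no information. A saturating counter, for example, has only two of them.

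Here the smoothness comes from entropy instead. Consider many independent summands, each a fair choice between two elements of $M$. Their sum has $s$ bits, so it reveals noticeable information about only $\bigo(s)$ of the choices. Every other choice is partly hidden by the remaining ones. A coupling of Mineka~\cite{mineka}, which turns out not to need inverses, shows that $t$ disjoint sets of summands that each hide a choice reduce its visibility to $\bigo(1/t)$. This assigns to each element of the universe a weight, comparable to its share of the variance in a real sum. The halving procedure that defines the weights resembles the one used for leverage scores by Cohen et al.~\cite{clmmps}.

The cells are arranged in levels, and each level is smoothed by the sparser ones, as in the iterated restrictions of Ajtai and Wigderson~\cite{aw}. For this, the sparser levels have to contain many generic tuples of length $\poly(s)$. A single level function with that much independence would not fit into memory. We therefore split the universe into groups and give each group its own level function. These functions are then read once, like the remaining random bits.

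One obstacle is left. The expansion of Forbes and Kelley~\cite{fk}, the usual way to combine bounded independence with smoothing, loses a factor $n$. Compensating for it needs nearly $\ln n$-wise independence, which is too expensive. Lemma~\ref{le:four} shows that $4$-wise independence suffices. Its proof bounds the non-linear part of a sum along a binary tree, in the manner of the sewing argument from rough path theory~\cite{lyons}.

\section{Notation and Preliminaries}
We write $[n]=\{0,\dots,n-1\}$, $\ld$ for the binary logarithm, and $[P]$ for the indicator of a predicate $P$. Two random variables are \emph{$\delta$-close} if their total variation distance is at most $\delta$. All constants, including those hidden by $\bigo$, are absolute.

Throughout, $M$ is a commutative monoid with $\size M\le2^S$, where the integer $S$ is at least a sufficiently large constant $C_1$. A function of the form~\eqref{eq:sum} is called an \emph{$(n,b)$-sum}. A random string $x$ \emph{fools} $F$ with error $\delta$ if $F(x)$ is $\delta$-close to the value of $F$ on a uniform string.

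The real functions on $M$ form a commutative algebra with a norm:
\[
 (\alpha\beta)(z):=\sum_{x+y=z}\alpha(x)\beta(y),\qquad
 \norm\alpha:=\sum_z\size{\alpha(z)},\qquad
 \norm{\alpha\beta}\le\norm\alpha\norm\beta .
\]
The point mass at $a$ is $\pt a$. A product of distributions is the distribution of a sum of independent samples. We will often use that multiplication by a distribution does not increase the norm. For a family $(\mu_i)$ we abbreviate $\mu_I:=\prod_{i\in I}\mu_i$.

The \emph{triangular discrimination} of two distributions is
\[
 \td(\alpha,\beta):=\sum_z\frac{(\alpha(z)-\beta(z))^2}{\alpha(z)+\beta(z)}\le2 ,
\]
where $0/0=0$. Like every $f$-divergence it is jointly convex, and it does not increase when the same Markov kernel is applied to both arguments.

\section{Lindeberg-type estimates for Commutative Monoids\label{sec:lindeberg}}
We start with the coupling that turns many weak smoothing steps into a strong one.

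\begin{lemma}\label{le:coupling}
Let $a,a'\in M$ and $\nu=\nu_1\cdots\nu_t$, where the $\nu_j$ are distributions with $\norm{(\pt a-\pt{a'})\nu_j}\le1$. Then $\td(\pt a\nu,\pt{a'}\nu)\le\frac4{t+1}$.
\end{lemma}
\begin{proof}
The pointwise minimum of $\pt a\nu_j$ and $\pt{a'}\nu_j$ has mass at least $\frac12$. Let $\gamma$ be that minimum scaled to mass $1$, and put $\alpha_j(x):=\nu_j(x)\gamma(x+a)/(\pt a\nu_j)(x+a)$. Define $\beta_j$ in the same way with $a'$. These are distributions with
\[
 \alpha_j\le2\nu_j,\qquad\beta_j\le2\nu_j,\qquad\pt a\alpha_j=\pt{a'}\beta_j .
\]
So $\nu_j=\frac14\alpha_j+\frac14\beta_j+\frac12\gamma_j$ for a distribution $\gamma_j$. Consequently $\nu$ is the average of $\alpha_I\beta_{U\setminus I}\prod_{j\notin U}\gamma_j$ over a uniform set $U\subseteq\{1,\dots,t\}$ and a uniform set $I\subseteq U$.

Fix $U$, let $u=\size U$, and let $\pi_k$ be the average conditioned on $\size I=k$. Applying $\pt a\alpha_j=\pt{a'}\beta_j$ to a uniform $j\in I$ gives $\pt a\pi_k=\pt{a'}\pi_{k-1}$ for $1\le k\le u$. Consider the kernel that sends $k\le u$ to $\pt a\pi_k$ and $u+1$ to $\pt{a'}\pi_u$. It maps the binomial distribution $\mathrm{Bin}(u,\frac12)$ to the conditional version of $\pt a\nu$, and its shift by one to the conditional version of $\pt{a'}\nu$. The triangular discrimination of the binomial distribution and its shift is
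\[
 \sum_k2^{-u}\binom{u+1}k\left(\frac{u+1-2k}{u+1}\right)^2=\frac2{u+1}.
\]
The lemma follows by convexity, since $\expect\frac1{u+1}\le\frac2{t+1}$.
\end{proof}

For the rest of this section fix distributions $\mu_i$ on $M$ and weights $\lambda_i\in[0,1]$. A distribution $\nu$ is \emph{smoothing} if for all $i$, with $a,a'$ drawn independently,
\[
 \expect_{a,a'\sim\mu_i}\td(\pt a\nu,\pt{a'}\nu)\le2\lambda_i .
\]
Let $\sigma_j(B)$ be the $j$-th elementary symmetric polynomial of the weights with index in $B$. From $(j+1)\sigma_{j+1}\ge(\sigma_1-j)\sigma_j$ we obtain
\begin{equation}\label{eq:heavy}
 \sigma_1(B)\ge j\quad\Longrightarrow\quad\sigma_j(B)\ge1 .
\end{equation}
Let $X_i\sim\mu_i$ be at least pairwise independent, and define for an index set $I$:
\begin{align*}
 \xi_i&:=\pt{X_i}-\mu_i, & Z_I&:=\prod_{i\in I}\pt{X_i}, & \Delta_I&:=Z_I-\mu_I,\\
 L_I&:=\sum_{i\in I}\xi_i\,\mu_{I\setminus\{i\}}, & R_I&:=\Delta_I-L_I .
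\end{align*}
The quantity to be bounded is $\expect\Delta_I$, the error in the distribution of $\sum_{i\in I}X_i$. The term $L_I$ is the linear part of $\Delta_I$ and has mean zero.

Call a function \emph{quadratic on $I$} if it is a sum of functions of at most two of the variables $X_i$, $i\in I$. If the $X_i$ are $2r$-wise independent, the expectation of a product of $r$ quadratic functions on disjoint sets is the product of their expectations.

\begin{lemma}\label{le:linear}
If $\nu$ is smoothing, there is a quadratic function $Q$ on $I$ with $\norm{L_I\nu}^2\le Q$ for every outcome and $\expect Q\le216\,\sigma_1(I)(1+\sigma_1(I))$.
\end{lemma}
\begin{proof}
Let $\pi:=\mu_I\nu$. For $a$ in the support of $\mu_i$ and $z$ in the support of $\pi$ put
\[
 \rho_i(a,z):=\frac{(\pt a\mu_{I\setminus\{i\}}\nu)(z)}{\pi(z)}-1 .
\]
Below, $z$ is sampled from $\pi$ and $a$ from $\mu_i$. Then $\norm{L_I\nu}=\expect_z\size{\sum_i\rho_i(X_i,z)}$ and $\expect_a\rho_i(a,z)=0$. Split $\rho_i$ into $\rho_i':=\rho_i[\rho_i\le1]$ and $\rho_i'':=\rho_i[\rho_i>1]$. By the properties of $\td$,
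\begin{equation}\label{eq:split}
 \expect_{a,z}\left((\rho_i')^2+\rho_i''\right)\le3\expect_{a,z}\frac{\rho_i^2}{2+\rho_i}
 =3\expect_a\td(\pt a\mu_{I\setminus\{i\}}\nu,\pi)\le6\lambda_i .
\end{equation}
With $m_i(z):=\expect_a\rho_i''(a,z)=-\expect_a\rho_i'(a,z)$ define
\[
 U:=\expect_z\Big(\sum_{i\in I}\big(\rho_i'(X_i,z)+m_i(z)\big)\Big)^2,\qquad
 V:=\sum_{i\in I}\expect_z\rho_i''(X_i,z).
\]
We have $\norm{L_I\nu}\le\sqrt U+V+\expect V$, so $Q:=3(U+V^2+(\expect V)^2)$ is a quadratic upper bound for $\norm{L_I\nu}^2$. The summands in $U$ are centered and pairwise independent. Hence~\eqref{eq:split} gives $\expect U+\expect V\le6\sigma_1(I)$. The summands of $V$ lie in $[0,1]$, so $\expect V^2\le\expect V+(\expect V)^2$. Together, $\expect Q\le18\sigma_1(I)+216\sigma_1(I)^2$.
\end{proof}

The next lemma is the central estimate. Its right-hand side has order $\frac32$ in the weights, and it vanishes if only one weight is non-zero.

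\begin{lemma}\label{le:four}
Let $\size B\le2^S$, let $(X_i)_{i\in B}$ be $4$-wise independent, and let $\nu=\prod_{c\in[4S]}\nu_c$ with every $\nu_c$ smoothing. Then, for a constant $C_2\ge2$:
\[
 \norm{(\expect\Delta_B)\nu}\le C_2S^7\sqrt{\sigma_1(B)\sigma_2(B)} .
\]
\end{lemma}
\begin{proof}
The left-hand side is at most $2$, and it is $0$ if $\size B\le1$. By~\eqref{eq:heavy} we may assume $\sigma_1(B)\le2$. Take a binary tree of height at most $S$ with leaves $B$, in which each inner node $v$ has two children $v0,v1$. We identify a node with its set of leaves.

Let $Q_v$ be the sum over $c\in[4S]$ of the functions given by Lemma~\ref{le:linear} for $L_v\nu_c$. Let $H_v$ be the sum of $Q_w$ over the nodes $w$ of the subtree at $v$, including $v$. Then $H_v$ is quadratic on $v$ and
\begin{equation}\label{eq:meanH}
 \expect H_v\in\bigo(S^2\sigma_1(v)).
\end{equation}

\emph{Bounds for a fixed outcome.} We claim that if $v$ has height at most $h$ and $\nu'$ is a product of $2h$ of the factors $\nu_c$, then
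\begin{equation}\label{eq:sewing}
 \norm{R_v\nu'}\le(1+\sqrt{H_v})^h(H_v-Q_v).
\end{equation}
At a leaf $R_v=0$. At an inner node, multiplying out $Z_v=Z_{v0}Z_{v1}$ gives
\[
 R_v=R_{v0}Z_{v1}+(\mu_{v0}+L_{v0})R_{v1}+L_{v0}L_{v1}.
\]
Write $\nu'=\nu_c\nu_{c'}\nu''$, and attach $\nu_c$ to $L_{v0}$, $\nu_{c'}$ to $L_{v1}$ and $\nu''$ to the terms $R$. This yields
\[
 \norm{R_v\nu'}\le\norm{R_{v0}\nu''}+(1+\sqrt{Q_{v0}})\norm{R_{v1}\nu''}+\sqrt{Q_{v0}Q_{v1}} .
\]
The last term is at most $Q_{v0}+Q_{v1}$, and $H_{v0}+H_{v1}=H_v-Q_v$. So~\eqref{eq:sewing} follows by induction.

If $\nu'$ is a product of $2S$ factors, we conclude that for every outcome
\begin{equation}\label{eq:pathwise}
 \norm{L_v\nu'}\le\sqrt{H_v},\qquad\norm{R_v\nu'}\le3S^2H_v,\qquad\norm{\Delta_v\nu'}\le4S\sqrt{H_v}.
\end{equation}
The first bound holds by definition. For $H_v\le S^{-2}$ the other two follow from~\eqref{eq:sewing}, because $(1+1/S)^S<3$. For $H_v>S^{-2}$ they follow from $\norm{\Delta_v}\le2$ and $2+\sqrt{H_v}\le3S^2H_v$.

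\emph{Taking expectations.} Iterating $\Delta_v=\Delta_{v0}\mu_{v1}+\mu_{v0}\Delta_{v1}+\Delta_{v0}\Delta_{v1}$ shows
\[
 \Delta_B=L_B+\sum_{v\text{ inner}}\Delta_{v0}\Delta_{v1}\,\mu_{B\setminus v}.
\]
Here $\expect L_B=0$. Moreover $\Delta_{v0}\Delta_{v1}=L_{v0}L_{v1}+R_{v0}\Delta_{v1}+L_{v0}R_{v1}$, and the first of these terms has mean zero. In the other two we give half of the factors of $\nu$ to each child and apply~\eqref{eq:pathwise}:
\[
 \norm{\expect(\Delta_{v0}\Delta_{v1})\nu}\le12S^3\expect\left(H_{v0}\sqrt{H_{v1}}+H_{v1}\sqrt{H_{v0}}\right).
\]
By the Cauchy--Schwarz inequality and $4$-wise independence,
\[
 \expect\left(H_{v0}\sqrt{H_{v1}}\right)\le\sqrt{\expect H_{v0}}\sqrt{\expect(H_{v0}H_{v1})}=\expect H_{v0}\sqrt{\expect H_{v1}} .
\]
In view of~\eqref{eq:meanH}, the node $v$ contributes $\bigo\big(S^6\sqrt{\sigma_1(v)}\sqrt{\sigma_1(v0)\sigma_1(v1)}\big)$. Over the inner nodes we have $\sum_v\sigma_1(v)\le S\sigma_1(B)$ and $\sum_v\sigma_1(v0)\sigma_1(v1)=\sigma_2(B)$. A second application of Cauchy--Schwarz completes the proof.
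\end{proof}

For small errors we also need an estimate of higher order, in which a factor $\size B$ is acceptable. It uses the expansion of Forbes and Kelley~\cite{fk}. Let $Z_i$ be $r$-wise independent random distributions with means $\mu_i$, let $\xi_i=Z_i-\mu_i$, and put
\[
 P_r(B'):=\sum_{I\subseteq B',\,\size I=r}\xi_I\,\mu_{B'\setminus I}.
\]
Multiply out $\prod_{i\in B}(\mu_i+\xi_i)$. The terms with between $1$ and $r$ factors $\xi_i$ have mean zero. The terms whose $(r+1)$-th such factor has index $j$ add up to $P_r(\{i\in B\mid i<j\})\,\xi_j\prod_{i>j}Z_i$. Therefore, for every distribution $\nu$:
\begin{equation}\label{eq:fk}
 \norm{(\expect Z_B-\mu_B)\nu}\le2\size B\max_{B'\subseteq B}\expect\norm{P_r(B')\nu}.
\end{equation}

\begin{lemma}\label{le:high}
Let $(X_i)_{i\in B}$ be $2r$-wise independent and let $\nu$ be a product of at least $r\ge1$ smoothing distributions. Then
$\norm{(\expect\Delta_B)\nu}\le2\size B(3200\,r)^{r/2}\sqrt{\sigma_r(B)}$.
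\end{lemma}
\begin{proof}
By~\eqref{eq:heavy} we may assume $\sigma_1(B)\le r$. As in color coding~\cite{ayz}, assign the elements of $B'\subseteq B$ independently and uniformly to classes $B_1,\dots,B_r$. The product $\prod_cL_{B_c}$ consists of those terms of $P_r(B')$ for which $I$ meets every class. Hence $P_r(B')$ is the average of this product multiplied by $r^r/r!\le e^r$.

For fixed classes, give one smoothing factor to each class, and let $Q_c$ be the function from Lemma~\ref{le:linear}. Then
\[
 \expect\Big\lVert\nu\prod_cL_{B_c}\Big\rVert\le\Big(\prod_c\expect Q_c\Big)^{1/2}
 \le\Big((432\,r)^r\prod_c\sigma_1(B_c)\Big)^{1/2}\le(432\,r)^{r/2}\sqrt{\sigma_r(B)} .
\]
Now apply~\eqref{eq:fk} and $432e^2\le3200$.
\end{proof}

\section{Explicit Pseudo-random Constructions\label{sec:tools}}
\subsection{Hash Families}
Let $\mathcal H_r([n],[2^c])$ be the $r$-wise independent family given by polynomials over a binary field~\cite{wc}. A member is described by $\bigo(r(c+\ld n))$ uniform bits. Let $d=\ceil{\ld n}$. Counting the trailing zeros of a function from $\mathcal H_r([n],[2^d])$ gives a family $\mathcal G_r([n])$. Its values lie in $[d+1]$, are $r$-wise independent, and satisfy $\prob(f(i)\ge t)=2^{-t}$ for $0\le t\le d$.

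We need the tail bound of Bellare and Rompel~\cite[Lem.~2.3]{br}. If $r\ge4$ is even and $N$ is a sum of $r$-wise independent variables in $[0,1]$, then for $a>0$:
\begin{equation}\label{eq:br}
 \prob(\size{N-\expect N}\ge a)\le8\left(\frac{r\expect N+r^2}{a^2}\right)^{r/2}.
\end{equation}

\subsection{Generators for Branching Programs}
A \emph{program with $T$ bits of memory} reads its input once from left to right, in single bits or in blocks. It has at most $2^T$ states after each step, and its transitions are arbitrary. It is fooled with error $\delta$ if its final state is $\delta$-close to the final state on uniform input.

Nisan's generator~\cite{nisan} produces $2\le N\le2^T$ bits that fool these programs with error $2^{-T}$, from a seed of length $\bigo(T\ld N)$. The following two lemmas are the construction of Nisan and Zuckerman~\cite{nz}. We instantiate it with the extractor of Guruswami et al.~\cite{guv}. For $2^{-T}\le\eps\le\frac12$ this is a function
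\[
 \ext:\{0,1\}^{6T}\times\{0,1\}^\ell\to\{0,1\}^T,\qquad\ell\in\bigo(\ld(T/\eps)),
\]
such that $\ext(X,y)$ is $\eps$-close to uniform if $X$ has min-entropy at least $4T$ and $y$ is uniform and independent. It is computable in polynomial time, and also in space $\bigo(T)$~\cite{knw-norms}.

\begin{lemma}\label{le:ext}
For independent uniform $X,y_1,\dots,y_N$, the blocks $\ext(X,y_k)$ fool every program with $T$ bits of memory with error $2N\eps$.
\end{lemma}
\begin{proof}
Consider the state before block $k$. The states of probability below $\eps2^{-T}$ have total probability at most $\eps$. Given any other state, $X$ has min-entropy at least $4T$. Thus the state together with the next block is $2\eps$-close to the state together with an independent uniform block. These errors add up over the steps.
\end{proof}

\begin{lemma}\label{le:nz}
For a constant $c\ge1$ and large $S$, a seed of $\bigo(S)$ bits suffices to produce $S^c$ bits that fool every program with $cS$ bits of memory with error $2^{-c\sqrt S}$.
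\end{lemma}
\begin{proof}
Apply Lemma~\ref{le:ext} with $T=\ceil{cS}$ and $\eps=2^{-2c\sqrt S}$. For fixed $X$ we obtain a program that reads the strings $y_k$, and $\Omega(\sqrt S)$ of these fit into one block. After a constant number of repetitions a single block remains. The total error is $\bigo(S^c\eps)$.
\end{proof}

\section{The Hash Family\label{sec:family}}
The construction has two stages. This section gives a family with a long description that can be read once in small space. The next section compresses the description.

Fix $n\le2^S$, a power of two $\theta\ge S^{20}$ and an even number $r$ with $4\le r\le S$, and let
\[
 d:=\ceil{\ld n},\qquad m:=\theta^6,\qquad K:=72S^2 .
\]
The family is shown in Algorithm~\ref{alg:family}, where all functions are drawn independently. We call $g(i)$ the \emph{group} of $i$ and $f_{g(i)}(i)$ its \emph{level}. The elements with a given group and level form a \emph{cell}.

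\begin{algorithm}[h]
\begin{tabbing}
\quad\=\quad\=\quad\=\kill
\textbf{function} $\mathrm{init}()$\\
\>$g\gets\mathrm{random}\ \mathcal H_r([n],[m])$\\
\>\textbf{for} $k\in[m]$\\
\>\>$f_k\gets\mathrm{random}\ \mathcal G_r([n])$\\
\>\>$h_{k,t}\gets\mathrm{random}\ \mathcal H_{2r}([n],[2^b])$ \textbf{for} $t\in[d+1]$\\[1ex]
\textbf{function} $\mathrm{hash}(i)$\\
\>$k\gets g(i)$;\quad $t\gets f_k(i)$\\
\>\textbf{return} $h_{k,t}(i)$
\end{tabbing}
\caption{The hash family before compression}
\label{alg:family}
\end{algorithm}

Two properties follow by conditioning on $g$. First, the groups and levels of any $r$ distinct elements are $2r$ independent variables. Second, given $g$, the levels of \emph{any number} of elements from distinct groups are independent.

\subsection{Overall Proof}
\begin{theorem}\label{th:family}
The string $x_i=\mathrm{hash}(i)$ fools every $(n,b)$-sum with error
\[
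 2^{-S/2}+\theta^{-r/4}+\min\left(\theta^{-1/2},\,n\theta^{-r/4}\right).
\]
\end{theorem}
The proof occupies the rest of this section. Fix a sum $F$, and let $\mu_i$ be the distribution of $\varphi_i$ on a uniform argument. Let $x^{(t)}$ be the string that uses $\mathrm{hash}(i)$ for the elements of level below $t$ and fresh uniform values for the others. Then $x^{(0)}$ is uniform and $x^{(d+1)}=x$. It is enough to compare $F(x^{(t)})$ with $F(x^{(t+1)})$ for each $t\in[d+1]$, so let us fix $t$.

In both strings an element of level above $t$ contributes an independent sample from $\mu_i$. We generate this sample in two steps. A \emph{switch} is a pair $e=(a,a')\in M^2$, with mean $\bar e:=\frac12(\pt a+\pt{a'})$. Draw independently for each $i\in[n]$ a switch $e_i\sim\mu_i\otimes\mu_i$, where $\otimes$ denotes the product measure, and a uniform \emph{color} in $[4S]$. The sample is a fair choice between the two entries of $e_i$. Define
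\[
 \nu_c:=\prod_{\substack{i\text{ of color }c\\\text{and level}\,>\,t}}\bar e_i,\qquad\nu:=\prod_{c\in[4S]}\nu_c .
\]
Now condition on the groups, levels, switches and colors, and on the hash values of the levels below $t$. Let $B_k$ be the cell with group $k$ and level $t$, and put $X_i:=\varphi_i(h_{k,t}(i))$ for $i\in B_k$. For some $a\in M$, the conditional distributions of $F(x^{(t)})$ and $F(x^{(t+1)})$ are
\[
 \pt a\,\nu\prod_k\mu_{B_k}\qquad\text{and}\qquad\pt a\,\nu\prod_k\expect Z_{B_k}.
\]
Exchanging one cell at a time, their distance is at most
\begin{equation}\label{eq:hybrid}
 \sum_{k\in[m]}\norm{(\expect\Delta_{B_k})\nu}.
\end{equation}
To bound this with the results of Section~\ref{sec:lindeberg}, we have to
\begin{itemize}
\item find small weights that do not depend on any of the random choices, and
\item show that with high probability all $\nu_c$ are smoothing for these weights.
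\end{itemize}

\subsection{Weights}
A tuple of switches $(e_1,\dots,e_k)$ \emph{masks} the switch $(a,a')$ if $\norm{(\pt a-\pt{a'})\bar e_1\cdots\bar e_k}\le1$. Adding switches to the tuple preserves this. Given a distribution $\rho$ on switches, call $e$ \emph{exposed} if $24S$ independent samples from $\rho$ mask it with probability less than $\frac12$.

\begin{lemma}\label{le:exposed}
The exposed switches have probability at most $\frac12$ under $\rho$.
\end{lemma}
\begin{proof}
Fix any $24S+1$ switches. Choose an entry of each with an independent fair coin, and let $V\in M$ be the sum. Since the coins are independent, their mutual informations with $V$ add up to at most the entropy of $V$, which is at most $S\ln2$.

Suppose a switch is not masked by the others. Conditioning on either value of its coin then moves the distribution of $V$ by more than $\frac14$ in total variation. By Pinsker's inequality that coin has mutual information at least $\frac18$ with $V$. So there are at most $6S$ such switches.

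If the switches are independent samples from $\rho$, symmetry shows that the first is not masked by the others with probability at most $\frac14$. Given that it is exposed, this happens with probability more than $\frac12$.
\end{proof}

Let $\kappa:=\sum_i\mu_i\otimes\mu_i$, a measure on switches of mass $n$. We define sets $E_0\supseteq E_1\supseteq\dots$ with masses $w_j:=\kappa(E_j)$. The set $E_0$ is the support of $\kappa$. If $w_j>0$, let $\rho_j$ be the normalized restriction of $\kappa$ to $E_j$, and let $E_{j+1}$ consist of the members of $E_j$ that are exposed for $\rho_j$. Otherwise $E_{j+1}$ is empty. By the lemma, $w_j\le2^{-j}n$.

Put $q:=2^{-t}/(8S)$ and let $J$ be the least index with $qw_J<\theta$. Then $J\le d\le S$. Define
\[
 \lambda(e):=\begin{cases}16K/(qw_j)&\text{if }e\in E_j\setminus E_{j+1}\text{ with }j<J,\\1&\text{if }e\in E_J,\end{cases}
 \qquad\lambda_i:=\expect_{e\sim\mu_i\otimes\mu_i}\lambda(e).
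\]
Since $16KS\le\theta$, the weights lie in $[0,1]$ and satisfy
\begin{equation}\label{eq:total}
 2^{-t}\sum_i\lambda_i\le2^{-t}\left(w_J+\frac{16KJ}q\right)\le16S\theta=:\Lambda .
\end{equation}

\subsection{Smoothing}
\begin{lemma}\label{le:smooth}
The probability that some $\nu_c$ is not smoothing is at most $(2^{-S/2}+\theta^{-r/4})/(S+1)$.
\end{lemma}
\begin{proof}
If $t=d$, then $J=0$ and all weights are $1$, so every distribution is smoothing. Let $t<d$. Then $q$ is the probability that an element has level above $t$ and a given color.

Fix a color $c$ and an index $j<J$. Let $A$ be the set of elements $i$ with level above $t$, color $c$ and $e_i\in E_j$. Its size $N$ has mean $\bar N=qw_j\ge\theta$. Call a tuple of elements \emph{transversal} if its entries lie in distinct groups, and say that it masks $e$ if its switches do. Consider the following events:
\begin{enumerate}[(i)]
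\item $N\ge(1-1/K)\bar N$.
\item Each group contains at most $\bar N/(4K^2)$ elements of $A$.
\item For each $e\in E_j\setminus E_{j+1}$, at most $\bar N^K/16$ transversal tuples in $A^K$ fail to mask $e$.
\end{enumerate}

By~\eqref{eq:br}, event (i) fails with probability at most $8(2rK^2/\theta)^{r/2}\le8\theta^{-r/3}$.

For (ii), let $N_k$ count the elements of $A$ in group $k$. By $r$-wise independence, $\expect\binom{N_k}r\le(\bar N/m)^r/r!$. Because $\bar N/(4K^2)\ge2r$, a violation in group $k$ implies $\binom{N_k}r\ge(\bar N/(8K^2))^r/r!$. So (ii) fails with probability at most $m(8K^2/m)^r\le\theta^{-r/3}$.

For (iii), fix $e$ and let $W\subseteq E_j^K$ be the set of tuples of switches that do not mask it. The switch $e$ is not exposed for $\rho_j$, and $K=3S\cdot24S$. Therefore $\rho_j^{\otimes K}(W)\le2^{-3S}$. Given $g$, the levels, colors and switches of a transversal tuple are independent. The expected number of transversal tuples in $A^K$ that fail to mask $e$ is thus
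\[
 \sum_{(i_1,\dots,i_K)\text{ transversal}}q^K\prob\big((e_{i_1},\dots,e_{i_K})\in W\big)\le q^K\kappa^{\otimes K}(W)\le2^{-3S}\bar N^K .
\]
By Markov's inequality the condition fails for $e$ with probability at most $16\cdot2^{-3S}$. There are at most $4^S$ switches over all $j$.

Altogether, the three events hold for all $c$ and $j$ except with probability
\[
 36S^2\theta^{-r/3}+64S\,2^{-S}\le\frac{\theta^{-r/4}+2^{-S/2}}{S+1}.
\]

Assume they hold, and let $e=(a,a')\in E_j\setminus E_{j+1}$ with $j<J$. By (i) we have $N\ge\bar N/2$ and $N^K\ge\bar N^K/4$. By (ii), the fraction of tuples in $A^K$ that are not transversal is at most $\binom K2\bar N/(4K^2N)\le\frac14$. By (iii), at most another quarter are transversal and fail to mask $e$. Hence at least half of the tuples with distinct entries mask $e$.

Cut a uniformly random ordering of $A$ into $\lfloor N/K\rfloor\ge\bar N/(4K)$ disjoint tuples. On average at least half of them mask $e$. So there exist at least $\bar N/(8K)$ disjoint tuples that do. The product of their means is a factor of $\nu_c$, and Lemma~\ref{le:coupling} gives
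\[
 \td(\pt a\nu_c,\pt{a'}\nu_c)\le32K/\bar N=2\lambda(e).
\]
For $e\in E_J$ the bound $2\lambda(e)$ is trivial. Averaging over $e\sim\mu_i\otimes\mu_i$ shows that $\nu_c$ is smoothing.
\end{proof}

\subsection{Accuracy}
\begin{proof}[Proof of Theorem~\ref{th:family}]
There are at most $S+1$ levels. Summed over them, the exceptional events of Lemma~\ref{le:smooth} account for the error $2^{-S/2}+\theta^{-r/4}$. Outside these events, Lemmas~\ref{le:four} and~\ref{le:high} apply to every term of~\eqref{eq:hybrid}. Their right-hand sides are non-negative, so we may average them over all outcomes.

An element lies in $B_k$ with probability at most $2^{-t}/m$, and these events are $r$-wise independent. The weights are not random. Hence~\eqref{eq:total} implies
\[
 \expect\sigma_j(B_k)\le(\Lambda/m)^j\qquad\text{for }j\le r .
\]
With Lemma~\ref{le:four} and Cauchy--Schwarz, the total contribution of all cells is at most
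\[
 (S+1)\,m\,C_2S^7(\Lambda/m)^{3/2}\le\theta^{-1/2}.
\]
With Lemma~\ref{le:high} and $3200\,r\Lambda\le\theta^2$, it is also at most
\[
 (S+1)\,m\cdot2n\,(3200\,r\Lambda/m)^{r/2}\le2(S+1)\,n\,\theta^{6-2r}\le n\theta^{-r/4}.\qedhere
\]
\end{proof}

\section{Reduction to optimal space\label{sec:main}}
Suppose each function in Algorithm~\ref{alg:family} is described by $\bigo(S)$ bits. Once $g$ is fixed, the contribution of group $k$ to the sum can be computed by a program with $\bigo(S)$ bits of memory. It stores $f_k$, reads $h_{k,0},\dots,h_{k,d}$ in turn, and adds the contribution of each cell to a running total. The same program can go through all groups.

For $\delta\ge1/\poly(S)$ this already finishes the construction: take $r=4$ and $\theta=\poly(S)$, and apply Lemma~\ref{le:nz}. To reach smaller errors we use the family twice.

\begin{theorem}\label{th:main}
Let $n,b,s\ge1$ and $0<\delta<1$. There is an explicit generator with seed length $\bigo(s+b+\ln n+\ln^2(\delta^{-1}))$ that fools with error $\delta$ every $(n,b)$-sum over every commutative monoid with at most $2^s$ elements.
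\end{theorem}
\begin{proof}
Let $S:=\ceil{\max(C_1,\,s+b+\ld n+\ld^2(\delta^{-1}))}$. It suffices to achieve the error $\delta_0:=2^{-\sqrt S}$. There are five steps, each with error at most $\delta_0/5$. A step may set aside some uniform bits as part of the seed. The later steps are valid for every fixed value of those bits, so the errors add up.

\emph{Step 1.} Use Algorithm~\ref{alg:family} with $r=4$ and $\theta=2^{\lceil3\sqrt S\rceil}$. By Theorem~\ref{th:family} the error is at most $2^{-S/2}+\theta^{-1}+\theta^{-1/2}\le\delta_0/5$. Each function has $\bigo(S)$ bits. Put $g$ into the seed. What remains is a sum over $n':=\theta^6\le2^{18\sqrt S+6}$ groups. Each term depends on its own $\bigo(S^2)$ uniform bits and is computed from them with $\bigo(S)$ bits of memory.

\emph{Step 2.} Produce the bits of each group with an independent copy of the generator of Lemma~\ref{le:nz}, with error $\delta_0/(5n')$ per group. This leaves an $(n',\bigo(S))$-sum.

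\emph{Step 3.} Such a sum is a program with $\bigo(S)$ bits of memory that reads $n'$ blocks. Apply Lemma~\ref{le:ext} with $\eps=\delta_0/(10n')$, and put $X$ into the seed. For fixed $X$, term $k$ depends only on $y_k$. So we obtain an $(n',b')$-sum with $b'\in\bigo(\sqrt S)$.

\emph{Step 4.} Use Algorithm~\ref{alg:family} for this sum, now with $r=2\lceil3\sqrt S\rceil$ and with $\theta$ the least power of two that is at least $S^{20}$. Then $\theta^{r/4}\ge2^{30\sqrt S}$, and the error is at most $2^{-S/2}+2n'\theta^{-r/4}\le\delta_0/5$. Each function has $\bigo(r(\ld n'+b'+\ld S))\subseteq\bigo(S)$ bits. Put the new $g$ into the seed.

\emph{Step 5.} There are now $\poly(S)$ groups. Their functions form a string of $\poly(S)$ bits, from which the sum is computed with $\bigo(S)$ bits of memory. Produce this string with Lemma~\ref{le:nz}.

The seed consists of the two functions $g$, the string $X$ and the seed of the last step. Each of them has $\bigo(S)$ bits.
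\end{proof}

\begin{corollary}\label{co:sketch}
Consider a mergeable sketch with $s$ bits of state that uses a uniformly random function $[n]\to\{0,1\}^b$. The function can be replaced by an explicit one, described by $\bigo(s+b+\ln n+\ln^2(\delta^{-1}))$ bits, such that for every input and every merge tree the final state is $\delta$-close to the original one.
\end{corollary}
\begin{proof}
Let $\varphi_i(y)$ be the sum of the states produced by the updates for $i$ when its hash value is $y$. The final state is~\eqref{eq:sum}.
\end{proof}

The sketch and its estimator are left untouched, so every probability bound from the idealized analysis carries over up to $\delta$. For example, let $\delta$ be constant and $k\le n$. The algorithm of Flajolet and Martin with $k$ bitmaps runs in $\bigo(k\ln n)$ bits, and HyperLogLog with $k$ registers runs in $\bigo(k\ln\ln n+\ln n)$ bits. Any linear sketch with $k$ counters of $\bigo(\ln n)$ bits runs in $\bigo(k\ln n)$ bits, provided its columns are sampled independently from $\bigo(k\ln n)$ random bits each. If $s\ge\ln^2n$, the error can be taken polynomially small in $n$ at no asymptotic cost.

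\section{Extension to small failure probabilities\label{sec:small}}
For very small $\delta$ the term $\ln^2(\delta^{-1})$ dominates. It can be avoided by alternately shrinking the number of terms and the length of the hash values, which is the scheme of Gopalan, Kane and Meka~\cite{gkm}. Theorem~\ref{th:family} performs the first task. For the second we use their construction, with a proof that works in monoids.

\begin{lemma}\label{le:alphabet}
Let $n\le2^S$ and $\beta\ge2\ld n+4$. Identify $\{0,1\}^{2\beta}$ with a field and $\{0,1\}^\beta$ with a subset of it. Let the pairs $(u_i,v_i)$ of field elements be uniform and $2r$-wise independent, where $r=\ceil{16S/\beta}$. Let the $y_i\in\{0,1\}^\beta$ be uniform and independent of each other and of the pairs. Then $x_i=u_iy_i+v_i$ fools every $(n,2\beta)$-sum with error $2^{-S}$.
\end{lemma}
\begin{proof}
Apply~\eqref{eq:fk} with $\nu=\pt0$ to $Z_i:=2^{-\beta}\sum_y\pt{\varphi_i(u_iy+v_i)}$. Then $P_r(B')$ is a sum of at most $n^r2^{\beta r}$ terms
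\[
 2^{-\beta r}\mu_{B'\setminus I}\prod_{i\in I}\big(\pt{\varphi_i(u_iy_i+v_i)}-\mu_i\big),
\]
one for each set $I$ of size $r$ and each tuple $(y_i)_{i\in I}$. Each has Euclidean norm at most $2^{r-\beta r}$.

Two different terms involve at most $2r$ indices, with at most two arguments $y$ per index. The corresponding values $u_iy+v_i$ are independent, and some centered factor occurs in only one of the two terms. So their inner product has mean zero. The expected squared Euclidean norm of $P_r(B')$ is therefore at most $(4n2^{-\beta})^r\le2^{-\beta r/2}\le2^{-8S}$. This gives $\expect\norm{P_r(B')}\le2^{S/2-4S}$, and the lemma follows.
\end{proof}
The pairs cost $\bigo(S+\beta)$ bits, and after fixing them an $(n,\beta)$-sum remains.

\begin{theorem}\label{th:small}
In Theorem~\ref{th:main} the seed length can be replaced by $\bigo(T\ln^2T)$, where $T=s+b+\ln(n/\delta)$.
\end{theorem}
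\begin{proof}
Choose $S\in\bigo(T)$ with $S\ge\max(C_1,s,b,\ld n)$ and $S2^{-S/2}\le\delta$. As long as $n\ge S^{300}$, the following round reduces an $(n,\bigo(S))$-sum to a sum of at most $\sqrt n$ terms with arguments of $\bigo(S)$ bits.
\begin{enumerate}[(i)]
\item Apply Lemma~\ref{le:alphabet} $\bigo(\ld S)$ times, until $b\le4\ld n+8$.
\item Use Algorithm~\ref{alg:family}. Let $\theta$ be the largest power of two not exceeding $n^{1/12}$, and let $r\ge4$ be the least even number with $\theta^{r/4}\ge2^{2S}$. Then $\theta\ge S^{20}$, $r\le S$ and $r\in\bigo(S/\ld n)$, so each function has $\bigo(S)$ bits. The error is at most $2\cdot2^{-S/2}$. Put $g$ into the seed. There are $m\le\sqrt n$ groups.
\item Produce the bits of each group with an independent copy of Nisan's generator with error $2^{-2S}$. This leaves an $(m,\bigo(S\ld S))$-sum.
\item Apply Lemma~\ref{le:ext} with $\eps=2^{-2S}$ and put $X$ into the seed. This leaves an $(m,\bigo(S))$-sum, with a constant that does not depend on the round.
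\end{enumerate}
A round uses $\bigo(S\ld S)$ seed bits and has error at most $3\cdot2^{-S/2}$. After at most $\ld S$ rounds the sum depends on $\poly(S)$ bits. Nisan's generator supplies these with error $2^{-S}$ from a seed of length $\bigo(S\ld S)$. The total error is at most $S2^{-S/2}$.
\end{proof}

If the sketch only has to return a number in a target interval, the logarithmic factors can be avoided by taking a median. The outer stage of Karayel's algorithm then applies to every sketch.

\begin{corollary}
Suppose a sketch as in Corollary~\ref{co:sketch} returns, for every input, a number in a target interval with probability at least $1-\delta^*$, where $2^{-\sqrt{s+b+\ld n}}\le\delta^*\le\frac1{200}$. For every $\delta\le\delta^*$ there is a mergeable sketch without an oracle that fails with probability at most $\delta$ and whose state and seed together occupy
\[
 \bigo\left(s\,\frac{\ln(\delta^{-1})}{\ln((\delta^*)^{-1})}+b+\ln n+\ln(\delta^{-1})\right)\text{ bits.}
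\]
\end{corollary}
\begin{proof}
By Corollary~\ref{co:sketch} there is a set of seeds of length $\bigo(s+b+\ln n)$, of which a fraction $p\le2\delta^*$ fail on a given input. Run $l=\ceil{4\ln(\delta^{-1})/\ln((\delta^*)^{-1})}$ copies and return the median. Choose their seeds by a random walk on a strongly explicit expander with normalized second eigenvalue at most $\delta^*$ in absolute value. The walk needs $\bigo(l\ln((\delta^*)^{-1}))$ further bits~\cite[Sec.~5.1]{karayel}. By~\cite[Lem.~4.4]{karayel}, at least half of the copies fail with probability at most
\[
 \exp\left(-l\left(\tfrac12\ln((p+\delta^*)^{-1})-2e^{-1}\right)\right)\le(\delta^*)^{l/4}\le\delta.\qedhere
\]
\end{proof}

\section{Optimality}
Let $\delta<\frac12$ and $1\le s\le nb$. (For larger $s$ one can store the whole random function.) Suppose a generator with seed length $\ell$ fools all $(n,b)$-sums over commutative monoids with at most $2^s$ elements. It has at most $2^\ell$ outputs, which gives three bounds.
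\begin{itemize}
\item A sum over $\mathbb Z_2^s$ can copy the first $s$ bits of $x$. If $\ell<s$, at least half of its values never occur. Hence $\ell\ge s$.
\item A sum over $\mathbb Z_2$ can test whether $x_0$ is a value that the generator never produces. Hence $\ell\ge b$.
\item If $2^\ell<n$, linear algebra gives a non-empty set of indices $i$ such that the first bits of the $x_i$ have even parity for every output. Hence $\ell\ge\ld n$.
\end{itemize}
So $\ell\in\Omega(s+b+\ln n)$, even for generators that are not explicit. Theorem~\ref{th:main} matches this for all $\delta\ge2^{-\sqrt{s+b+\ln n}}$. The bound concerns generators that preserve the distribution of the state; a particular estimator may need fewer random bits.

\section{Runtime}
A streaming algorithm needs individual values $x_i$, and it never has to expand the seed of Theorem~\ref{th:main} in full. It computes the group $k$ of $i$ from Step~1 and the group of $k$ from Step~4. From the generator of Step~5 it retrieves one level function and one value function, which give $y_k$. The string $\ext(X,y_k)$ is the seed of group $k$ in Step~2. From it we retrieve one more level function and value function, which give $x_i$.

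A block of the generator of Lemma~\ref{le:nz} needs a constant number of extractor calls. Thus $x_i$ is obtained from a constant number of extractor calls and polynomial evaluations on strings of $\bigo(S)$ bits. This can be done in time $\poly(S)$, and also with $\bigo(S)$ bits of working memory. The same chain of evaluations, with polylogarithmically many steps, works for Theorem~\ref{th:small}.

If $\poly(S/\delta)$ bits of read-only memory are available, Algorithm~\ref{alg:family} with $r=4$ can be used directly. A hash value then costs three evaluations of polynomials of degree at most $7$. One such table can serve any number of sketches, with the error bound holding for each of them separately.

\section{Conclusion}
A random oracle saves a mergeable sketch at most a constant factor in space and an additive $\bigo(b+\ln n)$, as long as the permitted error is not below $2^{-\sqrt{s+b+\ln n}}$. This was known for individual problems through separate analyses, and it holds for all commutative monoids for a common reason. A state of $s$ bits can reveal only $\bigo(s)$ of many independent choices, and commutativity allows this weak smoothing to be amplified until only low moments matter.

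The main open question is whether the seed length $\bigo(s+b+\ln(n/\delta))$ can be reached for all $\delta$. As far as I know this is open even for the monoid $(\{0,1\},\max)$, where it is the problem of fooling combinatorial rectangles~\cite{gy}. A second question concerns sketches whose query procedure searches the universe using the hash function, since their answers are not functions of the state alone. Finally, the exponents in Section~\ref{sec:family} were chosen for convenience, and it would be useful in practice to know how few groups suffice.

\begin{thebibliography}{99}
\small
\bibitem{aw} M.~Ajtai and A.~Wigderson. Deterministic simulation of probabilistic constant depth circuits. FOCS 1985.
\bibitem{ams} N.~Alon, Y.~Matias and M.~Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. Syst. Sci.} 58(1), 1999.
\bibitem{ayz} N.~Alon, R.~Yuster and U.~Zwick. Color-coding. \emph{J. ACM} 42(4), 1995.
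\bibitem{armoni} R.~Armoni. On the derandomization of space-bounded computations. RANDOM 1998.
\bibitem{br} M.~Bellare and J.~Rompel. Randomness-efficient oblivious sampling. FOCS 1994.
\bibitem{bl} B.~Bollob\'as. \emph{Random Graphs}. Cambridge University Press, 2001.
\bibitem{blasiok} J.~B\l{}asiok. Optimal streaming and tracking distinct elements with high probability. \emph{ACM Trans. Algorithms} 16, 2020.
\bibitem{clmmps} M.~B. Cohen, Y.~T. Lee, C.~Musco, C.~Musco, R.~Peng and A.~Sidford. Uniform sampling for matrix approximation. ITCS 2015.
\bibitem{de} A.~De. Beyond the central limit theorem: asymptotic expansions and pseudorandomness for combinatorial sums. FOCS 2015.
\bibitem{hll} P.~Flajolet, \'E.~Fusy, O.~Gandouet and F.~Meunier. HyperLogLog: the analysis of a near-optimal cardinality estimation algorithm. AofA 2007.
\bibitem{fm} P.~Flajolet and G.~N. Martin. Probabilistic counting algorithms for data base applications. \emph{J. Comput. Syst. Sci.} 31(2), 1985.
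\bibitem{fk} M.~A. Forbes and Z.~Kelley. Pseudorandom generators for read-once branching programs, in any order. FOCS 2018.
\bibitem{gkm} P.~Gopalan, D.~M. Kane and R.~Meka. Pseudorandomness via the discrete Fourier transform. \emph{SIAM J. Comput.} 47(6), 2018.
\bibitem{gmrz} P.~Gopalan, R.~Meka, O.~Reingold and D.~Zuckerman. Pseudorandom generators for combinatorial shapes. \emph{SIAM J. Comput.} 42(3), 2013.
\bibitem{gy} P.~Gopalan and A.~Yehudayoff. Concentration for limited independence via inequalities for the elementary symmetric polynomials. \emph{Theory of Computing} 16, 2020.
\bibitem{guv} V.~Guruswami, C.~Umans and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM} 56(4), 2009.
\bibitem{indyk} P.~Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. \emph{J. ACM} 53(3), 2006.
\bibitem{jw} R.~Jayaram and D.~P. Woodruff. Perfect $L_p$ sampling in a data stream. FOCS 2018.
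\bibitem{jwy} B.~Jiang, X.~Wang and T.~Yao. Fixed-capacity limits of linearizable mergeable cardinality sketches: tight bounds and CapPCSA. arXiv:2611.40912, 2026.
\bibitem{knw-f0} D.~M. Kane, J.~Nelson and D.~P. Woodruff. An optimal algorithm for the distinct elements problem. PODS 2010.
\bibitem{knw-norms} D.~M. Kane, J.~Nelson and D.~P. Woodruff. On the exact space complexity of sketching and streaming small norms. SODA 2010. For the linear-space extractor see the appendix of arXiv:0811.3648.
\bibitem{karayel} E.~Karayel. An embarrassingly parallel optimal-space cardinality estimation algorithm. arXiv:2307.00985, 2023.
\bibitem{lrtv} S.~Lovett, O.~Reingold, L.~Trevisan and S.~Vadhan. Pseudorandom bit generators that fool modular sums. RANDOM 2009.
\bibitem{lyons} T.~J. Lyons. Differential equations driven by rough signals. \emph{Rev. Mat. Iberoamericana} 14(2), 1998.
\bibitem{mz} R.~Meka and D.~Zuckerman. Pseudorandom generators for polynomial threshold functions. \emph{SIAM J. Comput.} 42(3), 2013.
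\bibitem{mineka} J.~Mineka. A criterion for tail events for sums of independent random variables. \emph{Z. Wahrscheinlichkeitstheorie verw. Gebiete} 25, 1973.
\bibitem{nn} J.~Naor and M.~Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.} 22(4), 1993.
\bibitem{nisan} N.~Nisan. Pseudorandom generators for space-bounded computation. \emph{Combinatorica} 12(4), 1992.
\bibitem{nz} N.~Nisan and D.~Zuckerman. Randomness is linear in space. \emph{J. Comput. Syst. Sci.} 52(1), 1996.
\bibitem{pw} S.~Pettie and D.~Wang. Information theoretic limits of cardinality estimation: Fisher meets Shannon. STOC 2021.
\bibitem{wc} M.~N. Wegman and J.~L. Carter. New hash functions and their use in authentication and set equality. \emph{J. Comput. Syst. Sci.} 22(3), 1981.
\end{thebibliography}
\end{document}
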